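\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand\BV{{\bf V}}
\newcommand\BE{{\bf E}}
\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bG{{\mathbb G}}
\newcommand\bH{{\mathbb H}}
\renewcommand\P{{\mathbb P}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fm{{\mathfrak m}}
\newcommand\smin{\smallsetminus}
\newcommand\Htop{H^{\rm top}}
\newcommand\Mel{{\rm Mel}}

\numberwithin{equation}{section}

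\begin{document}

\title{Feynman integrals in configuration space and the motivic Galois group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which motives arise from massless Feynman integrals in configuration space.
In each even dimension $d\geq 4$, every mixed motive over $\Q$ is, up to a Tate twist, a
subquotient of the middle cohomology of the complement of the propagator quadrics, for
all graphs with a sufficiently large complete minor. These include primitive graphs of
$\phi^4$ theory. The same universality holds for the Euclidean integrals themselves, when
polynomial numerators and higher powers of the propagators are allowed: the motivic Galois
group acts faithfully on the motivic periods of the convergent residues. Passing to the
parametric form, we deduce that Brown's cosmic Galois group for graphs without masses and
momenta is the full Galois group of the cohomology of varieties over $\Q$, and that the
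primitive $\phi^4$ graphs suffice for this. The proof combines an incidence construction with
a comparison between the Hodge filtration and the Mellin transform.
\end{abstract}

\maketitle

\section{Introduction}

The appearance of multiple zeta values in massless Feynman integrals \cite{BroKre} led to the
question of how special the motives of quantum field theory are. For the hypersurfaces of the
parametric representation, Belkale and Brosnan \cite{BelBr1} proved that they are not special
at all: as the graph varies without restriction, their classes generate a localization of the
Grothendieck ring of varieties. Explicit non-Tate examples in $\phi^4$ theory were found by
Doryn \cite{Doryn1} and by Brown and Schnetz \cite{BroSch}, and Brown and Doryn \cite{BroDor}
showed for one of them that the class of the Feynman form is not of Tate type. Universality in
the Grothendieck ring, however, concerns an alternating sum of cohomology groups. It does not
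say which part of the cohomology is detected by the chain of integration.

The configuration space version of the question was set up by Ceyhan and Marcolli
\cite{CeyMar}. They computed the motive of the wonderful compactification
$\overline{Conf}_\Gamma(X)$ of a graph $\Gamma$, and found it to be mixed Tate whenever that of
the spacetime $X$ is. They left open the nature of the complement of the union $Z_\Gamma$ of
the propagator quadrics, which carries the regularized integrals, and in \cite{CeyMar2} they
avoided $Z_\Gamma$ by using non-algebraic forms. Since then, Doryn \cite{Doryn2} has related the
point counts of $Z_\Gamma$ to the $c_2$ invariant, Marcolli and Tabuada \cite{MarTab} have found
a non-Tate arrangement of massive quadrics in momentum space, and the intersections of the
components of $Z_\Gamma$ in four dimensions have been studied as varieties of lines in
\cite{HMPS}.

On the side of periods, Brown \cite{Brown1} attached motivic periods to all convergent
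parametric integrals, with arbitrary numerators. He defined the cosmic Galois group $C_{0,0}$
as the group that acts faithfully on the motivic periods of graphs without masses and momenta,
and proved that these periods span a finite dimensional space in each bounded weight. The
spaces of periods of individual graphs are discussed by Panzer \cite{Panzer}. As for lower
bounds, Portner \cite{Portner} recently showed that all single-valued multiple zeta values
occur.

Here we prove universality both for the motives and for the integrals. We begin with the
hypersurface complement. We show (Theorem \ref{thmMotives}) that, in any even dimension
$d\geq 4$, each mixed motive over $\Q$ is a subquotient of a Tate twist of its middle
cohomology, for {\em every} connected graph with a large enough complete minor. No
localization or alternating sum is involved, extensions are included, and the graph can be
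taken to be a primitive graph of $\phi^4$ theory.

We then turn to the residues. In \cite{CeyMar} these were described as mixed Tate periods,
because the exceptional divisors are mixed Tate. A residue form, however, retains its poles
along the strict transform of $Z_\Gamma$. Our main result (Theorem \ref{thmResidues}) is that,
once numerators are allowed, no restriction remains: every motive is a subquotient of a sum of
twists of the motives generated by convergent Euclidean residues, and the motivic Galois
group acts faithfully on these residues. We transfer this to the parametric integrals of any
biconnected graph with a large complete minor, and conclude that $C_{0,0}$ is as large as it
can be (Theorem \ref{thmCosmic}).

The geometric part of the proof adapts the von Staudt constructions used by Mn\"ev
\cite{Mnev}, Belkale--Brosnan \cite{BelBr1} and Lee--Vakil \cite{LeeVak}. It produces strata of
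$Z_\Gamma$ that lie far from the real locus, so the main problem is to show that the Euclidean
chain detects them. We insert logarithms of the propagators, as in the motivic Taylor
expansions of Brown and Dupont \cite{BroDup}, and use the injectivity of the Mellin transform,
which is familiar from \cite{LoeSab}, \cite{BBKP}. The new step is Proposition
\ref{propCyclic}. A submotive that is invisible to the chain is a mixed Hodge substructure, and
this forces it to contain classes that depend {\em polynomially} on the Mellin variables, to
which injectivity applies. The logarithms are then replaced by additional vertices. We do not
treat the scalar integrals with numerator $1$ on their own, and our statements on Euclidean
integrals concern motivic periods; see Remark \ref{remOpen}.

\section{Configuration spaces and their propagator quadrics}

In this section we introduce coordinates on the space of configurations modulo similarities,
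and we show that any projective hypersurface can be found along a stratum of $Z_\Gamma$.

\subsection{Hypersurface complements of graphs}

Fix an even integer $d\geq 4$, and let $V=\A^d$ over $\Q$, with the form
$q(x)=x\cdot x=\sum_i x_i^2$. Graphs are finite and connected, without looping edges, and have
vertex set $\BV_\Gamma$ and edge set $\BE_\Gamma$. For an edge $e$ with endpoints $v,w$ we write
$q_e=q_{vw}=q(x_v-x_w)$, and we set
$$ Z_\Gamma=\Big\{\prod_{e\in\BE_\Gamma}q_e=0\Big\}, \qquad
U_\Gamma=(V^{\BV_\Gamma}/V)\smin Z_\Gamma , $$
where $V$ acts by translations. The diagonals blown up in $\overline{Conf}_\Gamma(V)$ all lie in
$Z_\Gamma$, so the hypersurface complement of \cite{CeyMar} is $V\times U_\Gamma$. For a smooth
affine variety, $\Htop$ denotes the cohomology in degree equal to the dimension. We write $K_n$
for the complete graph on $\{0,\ldots,n-1\}$, and $\Omega$ for the standard projective volume
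form.

\begin{Definition}\label{defResidue}
Let $F$ be a Laurent polynomial over $\Q$ in the $q_e$, $e\in\BE_{K_n}$, homogeneous of degree
$-d(n-1)/2$. The form $F\,dx$ has at most a simple pole along the exceptional divisor of the
deepest diagonal, with Poincar\'e residue $F\,\Omega$ on its fiber $\P(V^n/V)$. If the integral
$$ P(F)=\int_{\P(V^n/V)(\R)} F\,\Omega $$
converges absolutely, we call it a Feynman residue.
\end{Definition}

The residue of a primitive log divergent graph is the case
$F=\prod_{e\in\BE_\Gamma}q_e^{1-d/2}$.

\subsection{Configurations modulo similarities}\label{gramSec}

Let $n\geq d+2$ be even. Let $Y^+$ be the variety of pairs $(g,t)$, where $g$ is a symmetric
$d\times d$ matrix with $g_{11}=1$, the product $m(g)$ of whose leading principal minors is
nonzero, and $t=(t_v)_{d<v<n}$ with $t_v\in\A^d$. Put $t_0=0$, and let $t_1,\ldots,t_d$ be the
standard basis. Then $Y^+$ is the quotient of an open subset of $V^n$ by the group of
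similarities: $q_{01}g$ is the Gram matrix of the basis $x_1-x_0,\ldots,x_d-x_0$, and $t_v$ is
the coordinate vector of $x_v-x_0$. The functions
$$ u_{vw}=q_{vw}/q_{01}=g(t_v-t_w,t_v-t_w) $$
generate $\cO(Y^+)$ together with $1/m(g)$, since the entries of $g$ and of $g\,t_v$ are linear
in them. We have $u_{01}=1$, and we write $u=(u_e)$ for the $r=\binom n2-1$ other functions.
Let $\delta_{vw}$ be the Gram determinant of $t_v,t_w$ with respect to $g$, and set
\begin{equation}\label{phidef}
A=\Q[u_e^{\pm1}], \qquad
\tau=\prod_{0<v<w}\frac{\delta_{vw}^3}{(u_{0v}u_{0w}u_{vw})^2}, \qquad
\phi=\tau^k\, m(g)\prod_{e\neq 01}(u_e-1)\in A ,
\end{equation}
with $k$ large. Let $Y\subset Y^+$ be the open set where all $u_e$ and $\phi$ are nonzero, and
let $N=\dim Y$. Since $\cO(Y)=A[1/\phi]$, the map $u$ embeds $Y$ as a closed subvariety of
$\{\phi\neq0\}\subset\bG_m^r$. The form
$$ \mu=(\det g)^{(n-d-2)/2}\,dg\wedge dt $$
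is nowhere zero on $Y^+$. It orients the set $\Sigma\subset Y(\R)$ where $g$ is positive
definite, which is open and closed in $Y(\R)$.

Let $Y'\to Y$ be the finite \'etale cover formed by the configurations in which $x_0=0$ and the
matrix $b=(x_1,\ldots,x_d)$ is upper triangular with $b_{11}=1$. The set $\Sigma'$ of real
points with all $b_{ii}>0$ maps bijectively to $\Sigma$. Rotating these configurations gives a
map $\Phi:SO_d\times Y'\to\P(V^n/V)$. The Jacobians of $b\mapsto {}^tb\,b$ and of the
factorization of a matrix into orthogonal and triangular factors are rational multiples of
$\prod b_{ii}^{d-i+1}$ and $\prod b_{ii}^{d-i}$, and $dx_v=\det b\,dt_v$ for $v>d$. Hence
\begin{equation}\label{gauge}
\Phi^*(F\,\Omega)=c\;{\rm Haar}\wedge F(u)\,\mu,\qquad c\in\Q^\times ,
\end{equation}
where Haar is an invariant volume form over $\Q$. Up to sets of measure zero,
$SO_d(\R)\times\Sigma'$ covers twice one half of the real projective space, and a reflection of
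$V$ exchanges the two halves.

Finally, the conormal bundle of $Y$ in the torus is the irreducible variety
$$ \Lambda=\Big\{(y,\nu)\in Y\times\A^r \ \Big|\ \sum_e\nu_e\,d\log u_e=0 \text{ at } y\Big\}. $$

\begin{Lemma}\label{lemChart}
For $k$ large, $\phi$ and all the $\phi\,u_e^{\pm1}$ are bounded on $\Sigma$. No nonzero linear
form $\sum\ell_e\nu_e$ with constant coefficients vanishes on $\Lambda$.
\end{Lemma}

\begin{proof}
If a Euclidean triangle has squared sides $p_1\leq p_2\leq p_3$, its Gram determinant is at most
$p_1p_2$, so its factor in $\tau$ is at most $p_1/p_3$. Each $u_e^{\pm1}$ is a product of at most
two ratios of squared sides, taken in distinct triangles with vertex $0$. Thus $\tau\leq1$ and
$\tau u_e^{\pm1}\leq 1$ on $\Sigma$, which gives the first statement.

Let $\lambda\in\C^n$ be nonzero with $\sum\lambda_v=0$. Then
$\sum_{v<w}\lambda_v\lambda_wq_{vw}=-q(\sum\lambda_vx_v)$, and this function vanishes to second
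order where $\sum\lambda_vx_v=0$. At such a configuration in $Y$, the vector
$\nu_{vw}=\lambda_v\lambda_wq_{vw}$ is therefore conormal. Suppose that $\ell$ vanishes on
$\Lambda$, and put $\ell_{01}=0$. The pairs $(\lambda,x)$ with $\sum\lambda_vx_v=0$ form an
irreducible variety, which has points over $Y$ because $n\geq d+2$. So
$\sum\ell_{vw}\lambda_v\lambda_wq_{vw}=0$ on all of it. Take $\lambda$ supported on three
vertices $i,j,l$, placed on a real line at mutual distances $|\lambda_i|,|\lambda_j|,|\lambda_l|$.
We obtain $\ell_{ij}\lambda_l+\ell_{jl}\lambda_i+\ell_{il}\lambda_j=0$ whenever
$\lambda_i+\lambda_j+\lambda_l=0$. Hence all the $\ell_e$ are equal, and so they are zero.
\end{proof}

\subsection{Incidence configurations in the plane}

We need a form of von Staudt's construction in which no unintended incidence occurs. Let
$f\in\Z[y_1,\ldots,y_a]$ be a nonconstant homogeneous polynomial.

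\begin{Lemma}\label{lemPlane}
There is an ordered list of distinct points and distinct lines in $\P^2(\C)$, containing an
incident pair $(p^*,L^*)$, with the following properties.
\begin{enumerate}
\item Apart from the incidence $(p^*,L^*)$, each member of the list is incident to at most two
earlier members.
\item The list begins with a line $\ell$, three points of $\ell$ that define the coordinates
$0,1,\infty$, and $a$ points of $\ell$ with integer coordinates $w^0_1,\ldots,w^0_a$.
\item In the small deformations that preserve all incidences other than $(p^*,L^*)$, the
coordinates $w_j$ of these $a$ points vary freely, and an equation of $L^*$ evaluated at $p^*$
is a unit times $f(w-w^0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first describe one arithmetic step. Suppose given points of the list on $\ell$ forming three
disjoint sets $\{p_1,p_1'\}$, $\{p_2,p_2'\}$, $\{p_3\}$, where $p_1=p_1'$ is allowed. Append
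general lines $L_i$ through $p_i$, for $i=1,2,3$, and the vertices $P_i$ of their triangle, with
$P_i$ opposite to $L_i$. Then append, in order,
$$ L_1'=P_1p_1',\quad L_2'=P_2p_2',\quad P_4=L_1'\cap L_2',\quad L_3'=P_3P_4,\quad
p_3'=L_3'\cap\ell . $$
By disjointness, the $P_i$ lie off $\ell$ and no three of them are collinear. By Desargues'
involution theorem, the pairs $(p_i,p_i')$ belong to one involution of $\ell$. Thus
$p_3'=p_2+p_2'-p_3$ if $p_1=p_1'=\infty$, and $p_3'=p_2p_2'/p_3$ if $(p_1,p_1')=(0,\infty)$.
This gives addition, subtraction and multiplication.

The collineations that fix $\ell$ pointwise act transitively on the points off $\ell$, and on
the lines other than $\ell$ through any point of $\ell$. So for general choices the $P_i$ lie on
no earlier line, and the six new lines are distinct from the earlier ones and contain no earlier
point off $\ell$. Condition (1) is therefore preserved, provided that $p_3'$ is a new point.

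Take distinct primes for the $w_j^0$, and append three points of $\ell$ with algebraically
independent coordinates $c_1,c_2,c_3$. Write $f(w-w^0)=f_+(w)-f_-(w)$, where $f_\pm$ are sums of
monomials, with repetitions. Starting from $c_2$ and multiplying by one $w_j$ at a time,
construct each required product $c_2w^\beta$, together with the intermediate ones, exactly once.
Then, starting from $c_1$, add the terms of $c_2f_+$ one at a time, add $c_3$, subtract the terms
of $c_2f_-$ one at a time, and subtract $c_3$. At $w=w^0$ the partial sums are first $c_1+c_2i$
with increasing integers $i$, and then $c_1+c_3+c_2i$ with decreasing $i$. So every value is new,
except for the last one, which is $c_1$. Omit this last point, let $L^*$ be the last line, and
let $p^*$ be the point $c_1$. By (1), any small motion of the $w_j$ extends to the whole list, and
$L^*$ then meets $\ell$ at $c_1+c_2f(w-w^0)$. This proves (3).
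\end{proof}

\subsection{Strata of the hypersurface}

\begin{Proposition}\label{propStratum}
There are an even $n$, distinct edges $e_0,\ldots,e_c$ of $K_n$, Laurent polynomials
$y_1,\ldots,y_a$ over $\Q$ in the remaining $u_e$, and a point $z\in Y^+(\C)$, such that:
\begin{enumerate}
\item $u_e(z)=0$ exactly when $e\in\{e_0,\ldots,e_c\}$, and the $\delta_{vw}$ and the $u_e-1$ in
\eqref{phidef} are nonzero at $z$;
\item $u_{e_1},\ldots,u_{e_c},y_1,\ldots,y_a$ vanish at $z$, with independent differentials;
\item on $S=\{u_{e_1}=\cdots=u_{e_c}=0\}$, near $z$, the function $u_{e_0}$ is a unit times
$f(y)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We work over $\C$ in the conformal compactification of $V$, the projective quadric of the form
$q(x)-\lambda\lambda'$ on $V\oplus\C^2$. A point $x\in V$ is represented by $(x,1,q(x))$, and
the pairing of two such vectors is $-\frac12q(x-x')$. Let $O=(0,0,1)$. A hyperplane
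$\{\zeta\cdot x=h\}$ with $q(\zeta)=0$, which we call null, is represented by the point
$(\zeta,0,2h)$ of the quadric. This point is orthogonal to $O$, its pairing with $x$ is
$\zeta\cdot x-h$, and the pairing of two null hyperplanes is $\zeta\cdot\zeta'$.

Let $\Pi=\C^2\times 0\subset V$. After a general projective transformation, the configuration of
Lemma \ref{lemPlane} lies in $\Pi$, none of its lines is isotropic, and no two of its points lie
on an isotropic line. Choose a basis of $\Pi^\perp$ made of null vectors that are pairwise
non-orthogonal. It defines null hyperplanes $H_1,\ldots,H_{d-2}$ with intersection $\Pi$. For
each line $L=\{\zeta'\cdot x=h\}\subset\Pi$ of the list, choose a null hyperplane $H_L$ with
trace $L$. Its normal is $\zeta'+\zeta''$, with $\zeta''\in\Pi^\perp$ and
$q(\zeta'')=-q(\zeta')\neq0$. Since $d-2\geq2$, this affine quadric is irreducible and lies in no
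hyperplane. For general choices, therefore, no two of our null hyperplanes are orthogonal.

Take as vertices $O$, the $H_i$, and then the points $p$ and the hyperplanes $H_L$ in the order of
the list. The orthogonal pairs are exactly the following: $O$ with each hyperplane, each $p$ with
each $H_i$, and $p$ with $H_L$ when $p\in L$. Let $e_0$ be the pair $(p^*,H_{L^*})$ and let
$e_1,\ldots,e_c$ be the others.

We claim that each vertex and its earlier neighbors along $e_1,\ldots,e_c$ are represented by
linearly independent vectors. For $H_i$ the only such neighbor is $O$. For a point $p$ they are
the $H_i$ and at most two $H_L$. These have independent normals, and $p$ alone has
$\lambda\neq0$. For $H_L$ they are $O$ and at most two points of $\Pi$, and independence follows
from $\zeta''\neq0$. The Jacobian matrix of the $c$ equations is block triangular, so by the
claim it has rank $c$.

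Consider a nearby solution of these equations. After a conformal transformation we may assume
that $O$ is unchanged. The $H_i$ then cut out a plane, in which the points $p$ and the traces of
the $H_L$ form a deformation as in Lemma \ref{lemPlane}(3). Conversely, any such deformation
lifts. So the $w_j$ have independent differentials on the space of solutions, and the pairing
along $e_0$ is a unit times $f(w-w^0)$. On a non-isotropic line, $q$ is a constant times the
square of the difference of the affine coordinates. Hence $w_j^2$ and $(w_j-1)^2$ are cross
ratios of the form $q_{ii'}q_{ll'}/q_{il}q_{i'l'}$ in the points $0,1,\infty,w_j$ of $\ell$, and
these are conformally invariant. We use them to define
$$ y_j=\tfrac12\big(1+w_j^2-(w_j-1)^2\big)-w_j^0 $$
as a Laurent polynomial in the nonvanishing $q_e$.

Now move all the vertices into $V$ by a general conformal transformation. Add $d+1$ points in
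general position, labelled $0,\ldots,d$, and one more if this is needed to make $n$ even. Then
$m(g)\neq0$, the new $q_e$ are nonzero, and $q_e\neq q_{01}$ for $e\neq01$. Also
$\delta_{vw}\neq0$, since for $x_v\neq x_w$ the expression
$q(x_v-x_0)q(x_w-x_v)-((x_v-x_0)\cdot(x_w-x_v))^2$ is a nonzero polynomial in $x_0$. The image $z$
of this configuration in $Y^+$ has the required properties.
\end{proof}

\section{Motives of hypersurface complements}

We now turn Proposition \ref{propStratum} into a statement on motives, first for complete graphs
and then for all the graphs that contract to them.

\subsection{Motives and projective hypersurfaces}\label{motSec}

Let $\cM$ be the Tannakian category of Nori motives over $\Q$ with rational coefficients
\cite{HMS}. The relative cohomology groups of varieties are objects of $\cM$, and the usual
pullback, boundary, K\"unneth, residue and trace maps are morphisms. There is a faithful exact
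functor to mixed Hodge structures. Every object is a subquotient of a finite sum of Tate twists of
objects $H^i(X,D)$, with $X$ smooth quasi-projective and $D$ a simple normal crossings divisor.
All that follows applies equally if $\cM$ is the full Tannakian subcategory generated by these
objects in the category of realizations used in \cite{Brown1}, \cite{Brown2}.

Let $\chi$ be the discriminant character of $q$, viewed as an Artin motive. It is trivial if $4$
divides $d$, and it is the character of $\Q(i)$ otherwise. By a {\em twist} we mean a tensor
product with some $\Q(k)$ or $\chi(k)$. The motives $\Htop$ of $SO_d$, of the sphere $\{q=1\}$ and
of $\P^{d-1}\smin\{q=0\}$ are twists of $\Q(0)$. We write $U_f=\P^{a-1}\smin\{f=0\}$.

\begin{Lemma}\label{lemHyper}
Every motive is a subquotient of a Tate twist of $\Htop(U_f)$, for some $f$.
\end{Lemma}

\begin{proof}
We first remove the divisor from a pair $(X,D)$. Write $D=D_1\cup D'$, with $D_1$ a smooth
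component. Let $\pi:X_1\to X$ be the smooth subvariety of the total space of $\cO(D_1)\oplus\cO$
on which the product $st$ of the two coordinates equals the canonical section of $\cO(D_1)$. Then
$\pi^{-1}D'$ has simple normal crossings, the open set $\{t\neq0\}$ is $X\times\bG_m$, and
$X_0=\{t=1\}$ is a section of $\pi$. There are morphisms
$$ H^{i+1}(X_1,X_0\cup\pi^{-1}D')\leftarrow H^{i+1}(X_1,X_0\cup\pi^{-1}D)\to H^i(X,D)(-1), $$
the second one given by restriction to $X\times\bG_m$. Both are isomorphisms. Indeed, for a
Hermitian metric, $X_1(\C)$ retracts fiberwise onto $\{|s|=|t|\}$, which is $X(\C)\times S^1$ with
the circles over $D_1$ collapsed to points. The left hand term is a direct summand of
$H^{i+1}(X_1,\pi^{-1}D')$. By induction, we are reduced to sums of Tate twists of groups $H^i(X)$
with $X$ smooth.

By taking products with copies of $\bG_m$, $\P^1$ and $\A^1$, we can make the degrees, the twists
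and the dimensions in such a sum all equal. After taking a disjoint union and applying
Jouanolou's device \cite{Jou}, it remains to treat $H^i(X)$, with $X\subset\A^l$ smooth and closed
of pure codimension $c\geq1$. By the Gysin sequence, $H^i(X)(-c)$ is a quotient of
$H^j(\A^l\smin X)$, where $j=i+2c-1$. Let $h_1,\ldots,h_s$ generate the ideal of $X$. The maps
$$ \Big\{\sum v_ih_i=1\Big\}\subset\Big\{\sum v_ih_i\neq0\Big\}\to\A^l\smin X $$
compose to an affine bundle, so $H^j(\A^l\smin X)$ injects into the cohomology of the middle term,
which is the complement of a projective hypersurface. By the Lefschetz theorem of Hamm and L\^e
\cite{HamLe}, the $j$-th cohomology of such a complement injects into that of its intersection
with a general linear subspace of dimension $j$.
\end{proof}

\subsection{Iterated residues along a stratum}

\begin{Proposition}\label{propRho}
Let $f$ and $n$ be as in Proposition \ref{propStratum}. There is a morphism $\rho$ from $H^N(Y)$
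to a Tate twist of $\Htop(U_f)$ such that, for each $j\geq0$, the classes of the forms in
$A\,\phi^j\mu$ map onto the de Rham realization of the target.
\end{Proposition}

\begin{proof}
Let $S_0$ be the component over $\Q$ of $S\cap\{y=0\}$ through $z$, let $b$ be its dimension and
$\kappa$ its function field. We may replace $Y^+$ by small affine neighborhoods of the generic
point of $S_0$. Then $Y$ becomes the complement of $\{u_{e_0}\cdots u_{e_c}=0\}$, and by faithful
flatness $u_{e_0}$ is a unit times $f(y)$ on $S$. Take the residues along
$u_{e_1}=0,\ldots,u_{e_c}=0$, which lead to $S\smin\{f(y)=0\}$. Then blow up $S_0$ in $S$ and take
the residue along the exceptional divisor $\P^{a-1}\times S_0$. We obtain a morphism
\begin{equation}\label{iterres}
H^N(Y)\to \Htop(U_f)\otimes H^b(S_0)(-c-1).
\end{equation}

Let $A^+\subset A$ be generated by the $u_{e_i}$ and by the $u_e^{\pm1}$ for the other edges. It
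contains the $y_i$, and its image $\bar A$ in $\kappa$ has fraction field $\kappa$. Choose among
the nonzero images of the $u_e$ a transcendence basis $\zeta_1,\ldots,\zeta_b$ of $\kappa$. After
shrinking, $\zeta$ makes $S_0$ a finite \'etale cover of an open subset of $\bG_m^b$. The trace,
followed by the residues along $\zeta_1=0,\ldots,\zeta_b=0$ in turn, is a morphism
$\lambda:H^b(S_0)\to\Q(-b)$. It sends $h\bigwedge d\log\zeta_i$ to the constant term of the
iterated Laurent expansion of ${\rm Tr}_{\kappa/\Q(\zeta)}h$. Let $\rho$ be the composite of
\eqref{iterres} with $\lambda$.

For any nonzero $b$-form $\theta$ on $S_0$ there is $\bar\beta\in\bar A$ with
$\lambda(\bar\beta\theta)\neq0$. In fact $\bar A$ spans $\kappa$ over $\Q(\zeta)$, so we can first
make the trace nonzero, and then multiply by a Laurent monomial in $\zeta$ to obtain a nonzero
constant term.

Every class in $\Htop_{dR}(U_f)$ is represented by a form $p(y)\Omega/f^l$, with $p$ homogeneous
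of degree $l\deg f-a$. By Proposition \ref{propStratum}(1), some multiple $\omega_1$ of
$\phi^j\mu$ by a monomial in the $u_{e_i}$ is regular and nonzero at $z$. For $\beta\in A^+$, the
form
$$ \frac{\beta\,p(y)\,\omega_1}{u_{e_0}^l\,u_{e_1}\cdots u_{e_c}}\in A\,\phi^j\mu $$
has at most a simple pole at each step. Its image under \eqref{iterres} is
$[p\,\Omega/f^l]\otimes[\bar\beta\theta]$, with $\theta\neq0$ independent of $\beta$. A suitable
choice of $\beta$ completes the proof.
\end{proof}

\subsection{Quotient graphs and universality}

\begin{Theorem}\label{thmMotives}
Let $d\geq4$ be even. For every motive $M$ there is an integer $n$ such that, for every connected
graph $\Gamma$ with a $K_n$ minor, $M$ is a subquotient of a Tate twist of $\Htop(U_\Gamma)$.
\end{Theorem}

\begin{proof}
After replacing $M$ by $M\oplus(M\otimes\chi)$, we may allow twists by $\chi$. Choose $f$ by Lemma
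\ref{lemHyper} and $n$ by Proposition \ref{propStratum}. Pull back along the map
$\bG_m\times SO_d\times Y'\to U_{K_n}$ given by scaling and rotation, and take the trace from $Y'$
to $Y$. This is a morphism from $\Htop(U_{K_n})$ to a twist of $H^N(Y)$. By \eqref{gauge}, it
sends the class of $F\,dx$ to a fixed nonzero multiple of the class of $F(u)\mu$, for each $F$
homogeneous as in Definition \ref{defResidue}. Its composite with $\rho$ is therefore onto, which
proves the statement for $K_n$.

A connected graph with a $K_n$ minor can be turned into $K_n$ by contracting edges and merging
multiple edges, and merging does not change $U_\Gamma$. So it suffices to show that, for an edge
$e$ of a simple graph $\Gamma$, a twist of $\Htop(U_{\Gamma/e})$ is a quotient of
$\Htop(U_\Gamma)$. Let $W\subset V^{\BV_\Gamma}/V$ be the affine open set where $q_{e'}\neq0$ for
all $e'\neq e$. The diagonal of $e$ in $W$ is $U_{\Gamma/e}$. Blowing it up and taking the residue
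along the exceptional divisor gives
$$ \Htop(U_\Gamma)\to\Htop(U_{\Gamma/e})\otimes\Htop(\P^{d-1}\smin\{q=0\})(-1). $$
The second factor is spanned by $\Omega/q^{d/2}$. For $h\in\cO(W)$, the form $h\,dx/q_e^{d/2}$
maps to $h|_{U_{\Gamma/e}}dx\otimes\Omega/q^{d/2}$, up to sign. Since
$\cO(W)\to\cO(U_{\Gamma/e})$ is onto, so is the residue map.
\end{proof}

\begin{rem}
For $d=2$ the hypersurface $Z_\Gamma$ becomes a hyperplane arrangement over $\Q(i)$, where its
complement is mixed Tate. The range of even dimensions in Theorem \ref{thmMotives} is thus
optimal.
\end{rem}

A {\em primitive $\phi^4$ graph} has all valences at most four and satisfies
$|\BE_\Gamma|=2(|\BV_\Gamma|-1)$, with $|\BE_\gamma|<2(|\BV_\gamma|-1)$ for all proper subgraphs
$\gamma$ having an edge. Such a graph is biconnected.

\begin{Lemma}\label{lemPrim}
For every $n$ there is a primitive $\phi^4$ graph with a $K_n$ minor.
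\end{Lemma}

\begin{proof}
Call a simple $4$-regular graph good if every edge cut with at least two vertices on each side
has at least six edges. Counting half edges shows that the removal of a vertex from a good graph
leaves a primitive $\phi^4$ graph; see \cite{Schnetz}. The graphs on $\Z/k$, $k\geq7$, with the
edges $\{i,i+1\}$ and $\{i,i+2\}$ are good. To pinch two disjoint edges is to subdivide both and
identify the two new vertices. This preserves goodness: a cut with exactly two vertices on one
side has at least six edges because the graph is simple, and any other cut to be considered is at
least as large as the cut that it induces on the old vertices.

Start from a good graph with pairwise disjoint edges $\gamma_i$ and $e_{ij}$, for $0\leq i<j<n$,
that all miss some vertex $v$. The $\gamma_i$ will be subdivided into paths. For each pair $i<j$,
pinch $e_{ij}$ with an edge of $\gamma_i$, and then one half of $e_{ij}$ with an edge of
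$\gamma_j$. Any two of the disjoint paths $\gamma_i$ are now joined by an edge. Remove $v$.
\end{proof}

\begin{Corollary}
Let $d=4$. Every period in the sense of Kontsevich and Zagier has the form
$(2\pi i)^k\int_\gamma\omega$, where $k\in\Z$, the form $\omega$ is regular of top degree on
$U_\Gamma$ over $\Q$, the graph $\Gamma$ is a primitive $\phi^4$ graph, and $\gamma$ is a compact
cycle in $U_\Gamma(\C)$ with rational coefficients.
\end{Corollary}

\begin{proof}
Each period is a matrix coefficient of a motive \cite{HMS}, and the matrix coefficients of a
subquotient are matrix coefficients of the ambient object. Apply Theorem \ref{thmMotives} and
Lemma \ref{lemPrim}.
\end{proof}

\section{Residues of Feynman integrals}

The cycles obtained so far are tubes around complex strata. We now show that the Euclidean chain
$\Sigma$ detects the same motives.

\subsection{Motivic periods of convergent integrals}

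Let $G$ be the Tannaka group of $\cM$ for the de Rham fiber functor. The ring $\cP^\fm$ of motivic
periods is spanned by the matrix coefficients $[H,\sigma,\omega]$, with $\sigma\in H_B^\vee$ and
$\omega\in H_{dR}$, and $G$ acts on it through $\omega$; see \cite{Brown2}. For $P\in\cP^\fm$, the
span of the Galois conjugates of $P$ is a representation of $G$, that is, a motive. We denote it by
$\langle P\rangle$. For fixed $\sigma$, the map $\omega\mapsto[H,\sigma,\omega]$ is equivariant, and
its kernel is a submotive of $H$ on which $\sigma$ vanishes. Multiplication of $P$ by a nonzero
period of a twist of $\Q(0)$ changes $\langle P\rangle$ by that twist.

Let $\omega$ be a rational form of top degree $l$ on a variety over $\Q$, and let $\Xi$ be an
oriented semialgebraic $l$-chain of real points, defined over $\Q$, on which $\omega$ is absolutely
integrable. A {\em model} is a smooth birational variety $X$ with a closed subset $D$ of smaller
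dimension, such that $\omega$ is regular on $X$, the closure of $\Xi$ in $X(\R)$ is compact, and its
boundary lies in $D$. We set
$$ I^\fm(\Xi,\omega)=[H^l(X,D),\Xi,\omega]. $$
The existence of models goes back to \cite{BelBr2}.

\begin{Lemma}\label{lemRules}
Models exist, and $I^\fm(\Xi,\omega)$ does not depend on the choice of one. On absolutely convergent
integrals it is linear in $\omega$, additive in $\Xi$, and multiplicative for products. For a
generically finite rational map $h$ it satisfies $I^\fm(\Xi,h^*\omega)=I^\fm(h_*\Xi,\omega)$.
\end{Lemma}

\begin{proof}
Choose a smooth projective variety on which the poles of $\omega$ and the boundary of $\Xi$ lie in a
simple normal crossings divisor. If a component of this divisor meets the closure of $\Xi$, then
$\Xi$ contains a local orthant with a face on it, so by convergence it is not a pole. Removing the
poles gives a model, and the same construction works for finitely many forms at once. Enlarging $D$
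does not change the matrix coefficient. Given $h$ and a model for its target, resolve $h$ to a
proper morphism onto that model. After enlarging $D$, its source with the preimage of $D$ is a model,
and the last formula follows from functoriality. Independence follows in the same way, from a
resolution of the closure of the graph of the birational map between two models. The other
statements follow from bilinearity and the K\"unneth formula.
\end{proof}

In particular, each Feynman residue has a motivic version $P^\fm(F)$. We give a meaning to a factor
$\log u_e$ in a motivic integral by adding a variable $t$ and integrating $dt/t$ from $1$ to $u_e$.
For a multi-index $\beta$ we write $\log^\beta u=\prod_e(\log u_e)^{\beta_e}$.

\subsection{Twisted forms and the Mellin transform}

We keep the notation of \S\ref{gramSec}. Let $R$ be the localization at the origin of the polynomial
ring $\C[\nu]$ in the $r$ variables $\nu_e$, and set
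$$ \nabla=d+\sum_e\nu_e\,d\log u_e\wedge, \qquad \cQ=H^N(\Omega^\bullet(Y)\otimes R,\nabla). $$
The map $\log u$ is a closed embedding of $\Sigma$ into the open set
$\{\lambda\,|\,\phi(e^\lambda)\neq0\}$ of $\R^r$. A polynomial $\omega=\sum\omega_\beta\nu^\beta$,
whose coefficients are regular $N$-forms on $Y_\C$, defines a distribution on that open set by
$$ T_\omega(\psi)=\sum_\beta\int_\Sigma(\partial^\beta\psi)(\log u)\,\omega_\beta . $$

\begin{Lemma}\label{lemSymbol}
One has $T_\omega=0$ if and only if $\omega\in\nabla(\Omega^{N-1}(Y_\C)[\nu])$. Multiplication by a
nonzero linear form in $\nu$ is injective on $\cQ$.
\end{Lemma}

\begin{proof}
Exact forms give zero by Stokes' formula. Let $\omega$ have degree $l$ in $\nu$, with top homogeneous
part $\omega_{(l)}$. We make two observations.

First, if $T_\omega=0$ then $\omega_{(l)}$ vanishes on $\Lambda$. Indeed, take $\psi=h^l\psi_0/l!$,
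where $\psi_0$ has small support and $h$ vanishes on $\log u(\Sigma)$ near it. Then
$T_\omega(\psi)=\int_\Sigma\psi_0\,\omega_{(l)}(dh)$. So $\omega_{(l)}$ vanishes on the real conormal
vectors over $\Sigma$, and these are Zariski dense in $\Lambda$.

Second, if $\omega_{(l)}$ vanishes on $\Lambda$, then $\omega$ is cohomologous to a form of lower
degree (to zero, if $l=0$). Indeed, since $u$ is an immersion, the ideal of $\Lambda$ is generated by
the components of $\sum\nu_e\,d\log u_e$. So $\omega_{(l)}=\sum\nu_e\,d\log u_e\wedge\eta$ with $\eta$
homogeneous of degree $l-1$, and we can subtract $\nabla\eta$.

The first statement follows by induction on $l$. If $\omega$ has minimal degree in a nonzero class,
then $\omega_{(l)}$ does not vanish on $\Lambda$. By Lemma \ref{lemChart} and the irreducibility of
$\Lambda$, the same holds for its product with a nonzero linear form $\ell$, so $\ell\omega$ is not
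exact. Injectivity is preserved on passing from $\C[\nu]$ to $R$.
\end{proof}

We next construct a partial compactification adapted to $\Sigma$. Let $\hat Y$ be the spectrum of the
subring $\Q[\phi,\phi u_e^{\pm1}]$ of $A$. Then $Y=\hat Y\smin\{\phi=0\}$, and $\Sigma$ is relatively
compact in $\hat Y(\R)$ by Lemma \ref{lemChart}. By blowing up centers over $\{\phi=0\}$, we obtain a
smooth $\tilde Y\to\hat Y$ on which $B=\tilde Y\smin Y$ is a simple normal crossings divisor and each
$u_e$ extends to a morphism to $\P^1$. There is a divisor $D_0\geq B$, supported on $B$, with
$\cO(-D_0)$ ample. For a divisor $D$ supported on $B$, let
$$ C(D)=(\Omega^\bullet_{\tilde Y}(\log B)(-D)\otimes R,\nabla), \qquad \cH=\bH^N(\tilde Y,C(B)), $$
and let $\iota:\cH\to\cQ$ be the restriction. We also fix a smooth projective $\bar Y\supset\tilde Y$
such that $\bar Y\smin Y$ has simple normal crossings.

\begin{Lemma}\label{lemMellin}
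The following statements hold.
\begin{enumerate}
\item The $R$-module $\cH$ is generated by forms $F\mu$, with $F\in A$, that are regular on $\tilde Y$
and vanish along $B$ to any prescribed order.
\item The Taylor expansion of $\int_\Sigma\omega\,u^\nu$ at $\nu=0$ defines an $R$-linear map
$\Mel:\cH\to\C[[\nu]]$, and $\ker\Mel\subset\ker\iota$.
\item The $R$-module $\cQ$ is finitely generated.
\item Suppose that $\phi^j\mu$ is regular on $\tilde Y$. For each $\omega\in A\,\phi^j\mu$ there is a
product $\Delta$ of nonzero linear forms with integer coefficients such that
$\Delta[\omega]\in\iota(\cH)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a component $B_i$ of $B$, let $\ell_i=\sum_e{\rm ord}_{B_i}(u_e)\,\nu_e$, and let $k$ be its
multiplicity in $D$. Multiplication by $\ell_i+k$ on $C(D)/C(D+B_i)$ is locally homotopic to zero.
The homotopy is the contraction with $z\,\partial/\partial z$, for a local coordinate $z$ defining
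$B_i$; this is the usual argument of \cite{Deligne}. So a power of $\ell_i+k$ kills the
hypercohomology of this quotient. If $k\neq0$, then $\ell_i+k$ is a unit of $R$.

It follows that $C(kD_0)\subset C(B)$ is a quasi-isomorphism for $k\geq1$. For large $k$, by Serre's
vanishing theorem, $\cH$ is therefore the cokernel of $\nabla$ on the global sections of $C(kD_0)$ in
degrees $N-1$ and $N$. If $\omega$ is a global $N$-form vanishing to high order along $B$, then
$\omega/\mu\in\phi^l\cO(\tilde Y)$ with $l$ large. The ring $\cO(\tilde Y)$ is a finite
$\cO(\hat Y)$-module inside $\cO(\hat Y)[1/\phi]$, so $\phi^l\cO(\tilde Y)\subset\cO(\hat Y)\subset A$
for large $l$. This proves (1).

For such forms, with polynomial coefficients in $\nu$, the integral $\int_\Sigma\omega\,u^\nu$ is
holomorphic in a tube $|{\rm Re}\,\nu|<\epsilon$, because the $\phi u_e^{\pm1}$ are bounded. It
vanishes on exact forms by Stokes' formula, so $\Mel$ is well defined. If $\Mel(\omega)=0$, the
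integral vanishes on $i\R^r$. Writing a test function as a Fourier integral, we find $T_\omega=0$, and
(2) follows from Lemma \ref{lemSymbol}.

The same homotopy on $\bar Y$, with $k<0$, shows that $\cQ$ is the hypercohomology of the logarithmic
complex of $(\bar Y,\bar Y\smin Y)$ with coefficients in $R$. This gives (3). Finally, an element of
$A$ can have a pole along $B_i$ only if $\ell_i\neq0$. So the form in (4) is a section of $C(D)$, for
some $D\leq B$ that differs from $B$ only along such components. The cokernel of
$\cH\to\bH^N(C(D))$ is then killed by a product of units and of nonzero forms $\ell_i$.
\end{proof}

\subsection{Logarithmic motives and the Hodge filtration}

Since $u_e\neq0,1$ on $Y$, the groups $H^1(\bG_m,\{1,u_e\})(1)$ form a Kummer variation $\cK_e$ of
mixed Hodge structures on $Y$. In the de Rham basis $1=[dt/t]$, $\epsilon=[dt/(u_e-1)]$, its connection
is $\nabla 1=\epsilon\,d\log u_e$, $\nabla\epsilon=0$, and $F^0$ is spanned by $1$. For a multi-index
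$\alpha$, let
$$ \cL_\alpha=\bigotimes_e{\rm Sym}^{\alpha_e}\cK_e,\qquad \fa_\alpha=(\nu_e^{\alpha_e+1})_e\subset R . $$
We identify $\nu_e$ with the sum of the elements $\epsilon$ of the $\alpha_e$ factors, with the rule
$\epsilon^2=0$ in each factor. The de Rham bundle of $\cL_\alpha$ is then
$(\cO\otimes R/\fa_\alpha,\nabla)$, and $F^{-l}$ is spanned by the monomials of degree at most $l$. With
$j_!$ denoting extension by zero from $Y$, set
$$ H_\alpha=H^N(\tilde Y,j_!\cL_\alpha),\qquad Q_\alpha=H^N(Y,\cL_\alpha). $$
Their complexifications are $\cH/\fa_\alpha\cH$ and $\cQ/\fa_\alpha\cQ$, since they are computed by the
complexes above modulo $\fa_\alpha$, and in top degree the cohomology is a cokernel. Note that
$Q_0=H^N(Y)$.

\begin{Lemma}\label{lemLog}
The groups $H_\alpha$ and $Q_\alpha$ underlie motives, with the following properties.
\begin{enumerate}
\item The map $\iota$, the reductions from $\alpha$ to $\beta\leq\alpha$, and the multiplications
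$\nu_e:Q_\alpha(1)\to Q_\alpha$ are morphisms of motives.
\item There is a Betti functional $\sigma_\alpha$ on $H_\alpha$ which is a nonzero multiple of the
coefficient of $\nu^\alpha$ in $\Mel$. Up to a Tate twist, the motivic periods
$[H_\alpha,\sigma_\alpha,\,\cdot\,]$ are spanned by elements $I^\fm(\Sigma,F\mu\log^\beta u)$, with
$F\mu$ as in Lemma \ref{lemMellin}(1).
\item For each $p$ there is a finite dimensional subspace of $\cH$ that maps onto $F^pH_\alpha$ for all
$\alpha$ with sufficiently large entries. The same holds for $\cQ$ and $Q_\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Pull back the universal stable curve along $u_e:\tilde Y\to\P^1=\overline{M}_{0,4}$, with marked
sections $0,\infty,1,u_e$, and remove the first two sections. Let $\pi:X_\alpha\to\tilde Y$ be the
fiber product of these families, the one for $e$ being taken $\alpha_e$ times. Let
$\partial\subset X_\alpha$ be the locus where some factor lies on one of the last two sections. Each
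family is proper before the removal, and is locally a product near the removed sections, so the direct
image under $\pi$ is computed fiber by fiber. Hence
$$ H^{N+|\alpha|}(X_\alpha,\partial\cup\pi^{-1}B)(|\alpha|)
=H^N\Big(\tilde Y,j_!\bigotimes_e\cK_e^{\otimes\alpha_e}\Big). $$
The permutations of the factors cut out $H_\alpha$ as a direct summand, and restriction to $Y$ gives
$Q_\alpha$ and $\iota$. Resolving the singularities of $X_\alpha$, which lie over $B$, does not change
these groups. The reductions are given by residues along $t=0$. Multiplication by $\epsilon$ in one
factor is such a residue followed by the boundary map of the section $t=u_e$. This proves (1).

Consider the chain over $\Sigma$ in which each coordinate $t$ runs from $1$ to the corresponding $u_e$.
Its closure in $X_\alpha(\R)$ is compact, because a point that lies between $1$ and $u_e>0$ does not
approach the sections $0$ or $\infty$ of the stable curve. Its boundary lies in
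$\partial\cup\pi^{-1}B$, so it defines a functional $\sigma_\alpha$. The class of $F\mu\,\nu^\beta$, for
$\beta\leq\alpha$, is represented by a sum of products of $F\mu$ with $|\beta|$ forms $dt/(u_e-1)$ and
$|\alpha-\beta|$ forms $dt/t$. If $F\mu$ vanishes to high enough order along $B$, these are regular on the
resolution of $X_\alpha$, which is then a model. By Lemma \ref{lemRules}, the corresponding motivic period
is
$$ \frac{\alpha!}{(\alpha-\beta)!}\;I^\fm(\Sigma,F\mu\log^{\alpha-\beta}u), $$
up to the Tate twist by $|\alpha|$. Together with Lemma \ref{lemMellin}(1), this proves (2).

For (3) we use the standard description of the Hodge filtration with coefficients in an admissible
unipotent variation: $F^p$ is the image of the hypercohomology of the $p$-th step of the filtered
logarithmic complex of the canonical extension, twisted by minus the divisor along which one extends by
zero \cite[\S3.11]{Saito1}. It agrees with the Hodge filtration of the pairs above by \cite{Saito2}. For
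$H_\alpha$, this step is the subcomplex
$$ \bigoplus_{i-|\beta|\geq p}\Omega^i_{\bar Y}(\log(\bar Y\smin Y))(-\bar B)\;\nu^\beta , $$
where $\bar B$ is the closure of $B$. Only monomials with $|\beta|\leq N-p$ occur. So this complex is
independent of $\alpha$ once all $\alpha_e\geq N-p$, and it is a subcomplex of the complex with
coefficients in $\C[\nu]$. Its hypercohomology is finite dimensional, and we take its image in $\cH$. For
$Q_\alpha$ one omits the twist by $-\bar B$.
\end{proof}

We can now prove that the chain $\Sigma$ detects the cohomology of $Y$.

\begin{Proposition}\label{propCyclic}
Suppose that $\phi^j\mu$ is regular on $\tilde Y$, and let $J\subset H^N(Y)$ be the submotive generated by
the classes of the forms in $A\,\phi^j\mu$. Then $J$ is a subquotient of a finite direct sum of Tate twists
of motives $\langle I^\fm(\Sigma,F\mu\log^\beta u)\rangle$, with $F\mu$ as in Lemma \ref{lemMellin}(1).
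\end{Proposition}

\begin{proof}
Choose finitely many forms in $A\,\phi^j\mu$ whose classes generate $J$. Choose a single $\Delta$ for them as
in Lemma \ref{lemMellin}(4), and let $\delta$ be its degree. For $\alpha=(k,\ldots,k)$, consider the motive
$$ J_k=\{(\xi,\eta)\in H_\alpha\oplus Q_\alpha(\delta)\ |\ \iota(\xi)=\Delta\eta\}. $$
Reduction of $\eta$ gives a morphism $\pi_k:J_k\to H^N(Y)(\delta)$, whose image contains $J(\delta)$. Let
$\overline H_\beta$ be the quotient of $H_\beta$ by the kernel of $[H_\beta,\sigma_\beta,\,\cdot\,]$. By Lemma
\ref{lemLog}(2), it is a quotient of a sum of motives of the kind listed in the statement. Reduction of $\xi$
gives a morphism
$$ J_k\to\bigoplus_{\beta\leq\alpha}\overline H_\beta , $$
with kernel $J_k'$. It suffices to show that $\pi_k(J_k')=0$ for large $k$.

By Lemma \ref{lemLog}(3), there are finite dimensional subspaces $W\subset\cH$ and $W'\subset\cQ$ that map onto
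$F^{-\delta}H_\alpha$ and $F^0Q_\alpha$ for all large $k$. Consider the decreasing sequence of subspaces
$$ W_k=\{(\xi,\eta)\in W\oplus W'\ |\ \Mel(\xi)\in\fa_\alpha\C[[\nu]],\ \
\iota(\xi)-\Delta\eta\in\fa_\alpha\cQ\}. $$
Let $(\xi,\eta)$ lie in all the $W_k$. Then $\Mel(\xi)=0$, so $\iota(\xi)=0$ by Lemma \ref{lemMellin}(2). By
Lemma \ref{lemMellin}(3) and Krull's intersection theorem, $\Delta\eta=0$. By Lemma \ref{lemSymbol}, $\eta=0$.
Since the sequence is eventually constant, we have $\eta=0$ on $W_k$ for all large $k$.

Now take an element of $F^{-\delta}J_k'$, and lift it to $(\xi,\eta)\in W\oplus W'$. All the $\sigma_\beta$ with
$\beta\leq\alpha$ vanish on $\xi$, so the lift lies in $W_k$, and $\eta=0$. Thus $\pi_k$ vanishes on
$F^{-\delta}J_k'$. But $F^{-\delta}$ of the target is $F^0H^N(Y)$, which is the whole space, and morphisms of
mixed Hodge structures are strict. Hence $\pi_k(J_k')=\pi_k(F^{-\delta}J_k')=0$.
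\end{proof}

\subsection{Logarithms from additional vertices}

It remains to remove the logarithms. We use a $d$-dimensional version of Frullani's integral, which has the
advantage of requiring only the rules of Lemma \ref{lemRules}.

\begin{Lemma}\label{lemFrullani}
Let $F\mu$ be as in Lemma \ref{lemMellin}(1). Up to multiplication by a nonzero period of a twist of $\Q(0)$,
the element $I^\fm(\Sigma,F\mu\log^\beta u)$ is a rational linear combination of motivic Feynman residues with
$n+|\beta|$ vertices.
\end{Lemma}

\begin{proof}
We replace $\Sigma$ by $\Sigma'$, so that the $x_v$ are vectors. The identity
$\log u_{vw}=\log(q_{vw}/q_{0v})+\log(q_{0v}/q_{01})$ holds for motivic integrals, by splitting and rescaling
the interval of integration. So we may assume that each logarithm is $\log(q(c)/q(b))$, where $b=x_w-x_v$ and
$c=x_{w'}-x_v$ have a common initial point. For each one, introduce a new vertex $x_v+y$, and put
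$$ \theta_b=\frac{dy}{q(y)^{d/2-1}\,q(y-b)},\qquad \theta=\frac{dy}{q(y)^{d/2}} . $$
Then
$$ \theta_b-\theta_c=\big(\theta_b-1_{|y|>|b|}\,\theta\big)-\big(\theta_c-1_{|y|>|c|}\,\theta\big)
+\big(1_{|y|>|b|}-1_{|y|>|c|}\big)\theta . $$
The first two terms are absolutely integrable on $\R^d$. A similarity that takes $b$ to $c$ carries one to the
other, so their $L^1$ norms are a fixed constant. In polar coordinates, the last term is half the product of the
volume form of the sphere with $dt/t$, for $t$ running from $1$ to $q(c)/q(b)$.

The form $F\mu$ is integrable against any product of the functions $|\log u_e|$. So all the integrals obtained
by inserting these terms converge absolutely. The similarity and the polar coordinates are rational maps once
$|b|$ and $|c|$ are adjoined, and Lemma \ref{lemRules} applies to them. The first two terms therefore cancel in
the motivic integral. Thus, replacing a logarithm by $\theta_b-\theta_c$ multiplies the motivic integral by half
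the motivic volume of the sphere.

When all the logarithms have been replaced, the integrand is $\mu\wedge\bigwedge dy$ times a Laurent polynomial
in the ratios $q_e/q_{01}$ of the enlarged configuration. Homogenize it, and apply \eqref{gauge} with the new
vertices rotated along with the others. We obtain a motivic Feynman residue, divided by a nonzero rational
multiple of the motivic volume of $SO_d$. Both volumes are nonzero periods of twists of $\Q(0)$.
\end{proof}

\begin{Theorem}\label{thmResidues}
Let $d\geq4$ be even. Every motive is a subquotient of a finite direct sum of twists of the motives
$\langle P^\fm(F)\rangle$ of Feynman residues in dimension $d$. The motivic Galois group $G$ acts faithfully on
the span of the motivic Feynman residues.
\end{Theorem}

\begin{proof}
Given a motive, choose $f$ by Lemma \ref{lemHyper} and $n$ by Proposition \ref{propStratum}. By Proposition
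\ref{propRho}, a Tate twist of $\Htop(U_f)$ is a quotient of the motive $J$ of Proposition \ref{propCyclic}.
That proposition and Lemma \ref{lemFrullani} give the first statement.

Let $G'$ be the kernel of the action on the residues, a normal subgroup of $G$. By the first statement, $G'$ acts
faithfully on $\Q(1)\oplus\chi(1)$. So it is diagonalizable. It is also central, since $[G,G']\subset G'$ acts
trivially on these rank one objects. The weight spaces of $G'$ in any motive are therefore submotives. There are
non-split extensions of $\Q(0)$ by $\Q(1)$ and by $\chi(1)$: the Kummer motives of $2$ and, if $\chi\neq1$, of the
norm one element $(3+4i)/5$. Hence $G'$ acts trivially on $\Q(1)$ and $\chi(1)$, and $G'=1$.
\end{proof}

For example, the first cohomology of any elliptic curve over $\Q$, and any irreducible Artin motive, occur up to
a twist as subquotients of the motive of a single convergent residue. In particular the motivic residues are not
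all mixed Tate, over any number field.

\subsection{Parametric integrals and the cosmic Galois group}

Let $\Psi_\Gamma=\sum_T\prod_{e\notin T}\alpha_e$ be the Kirchhoff polynomial, where $T$ runs over the spanning
trees. A {\em parametric period} of $\Gamma$ is the motivic integral, over the simplex $\{\alpha_e\geq0\}$ in
projective space, of an absolutely integrable form $p(\alpha)\,\Omega/\Psi_\Gamma^k$, where $k\geq1$ and $p$ is a
homogeneous polynomial over $\Q$ of the appropriate degree. The pair that defines the graph motive in
\cite{Brown1} is a model for each such integral, so these are motivic Feynman periods of type $(0,0)$ in Brown's
sense.

\begin{Lemma}\label{lemParam}
Let $d=4$. Each motivic Feynman residue with $n$ vertices is the product of a parametric period of $K_n$ with a
nonzero period of a Tate motive of rank one. If $n\geq 3$ and $\Gamma$ is biconnected with a $K_n$ minor, every
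parametric period of $K_n$ is a parametric period of $\Gamma$.
\end{Lemma}

\begin{proof}
Write $F=h(x)/\prod_eq_e^k$, with $h$ a homogeneous polynomial and $k\geq1$. Consider the integral of
$$ \frac{h(x)\,\Omega(x)\wedge\prod_e\alpha_e^{k-1}\,\Omega(\alpha)}{(\sum_e\alpha_eq_e)^{k\binom n2}} $$
over the product of the real projective space with the simplex. The substitution $\alpha_e\mapsto\alpha_e/q_e$
shows that it converges absolutely, and that its motivic version is a nonzero rational multiple of $P^\fm(F)$.

On the other hand, $\sum\alpha_eq_e$ is the quadratic form $L\otimes q$, where $L$ is the reduced Laplacian matrix.
On a chart of the simplex write $L={}^tb\,b$, with $b$ triangular, and substitute $y=bx$. Expand $h(b^{-1}y)$ in
monomials of $y$. All norms on the homogeneous polynomials of a given degree are equivalent, so each term gives an
absolutely convergent integral. The motive $\Htop(\P^{4n-5}\smin\{y\cdot y=0\})$ is Tate of rank one. So the motivic
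integral over $y$ of each monomial is a rational multiple of a fixed nonzero period of this motive. The sum of the
resulting coefficients is the spherical average of $h(b^{-1}y)$, a polynomial in the entries of $L^{-1}$. We are left
with an absolutely integrable form in $\alpha$, with poles only along $\det L=0$. After the substitution
$\alpha_e\mapsto1/\alpha_e$, the matrix-tree theorem shows that its poles lie along $\Psi_{K_n}=0$ and the coordinate
hyperplanes. Convergence excludes the latter. This proves the first statement.

The second statement is the monotonicity under minors known from \cite{Brown1}, \cite{Panzer}; we check it for
convergent motivic integrals. If $e$ is neither a loop nor a bridge, then $\Psi_\Gamma=\alpha_e\Psi'+\Psi''$, where
$\Psi'$ and $\Psi''$ are the polynomials of the deletion and of the contraction of $e$. The substitution
$\alpha_e=t\,\Psi''/\Psi'$ gives
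$$ \frac{\Psi'\,d\alpha_e}{\Psi_\Gamma^{k+1}}=\frac{1}{(\Psi'')^k}\,\frac{dt}{(1+t)^{k+1}},\qquad
\frac{\alpha_e^{k-1}\Psi''\,d\alpha_e}{\Psi_\Gamma^{k+1}}=\frac{1}{(\Psi')^k}\,\frac{t^{k-1}dt}{(1+t)^{k+1}}. $$
Both motivic integrals over $0<t<\infty$ equal $1/k$. So the parametric periods of the deletion and of the contraction
are parametric periods of $\Gamma$. Finally, $\Psi_\Gamma$ depends only on the cycle matroid, and a connected minor of a
connected matroid can be reached by single deletions and contractions through connected matroids \cite[\S4.3]{Oxley}.
\end{proof}

\begin{Theorem}\label{thmCosmic}
For every motive $M$ there is an integer $n$ such that, for every biconnected graph $\Gamma$ with a $K_n$ minor, $M$ is a
subquotient of a finite direct sum of Tate twists of the motives $\langle P\rangle$ of parametric periods $P$ of $\Gamma$.
The group $G$ acts faithfully on the parametric periods of primitive $\phi^4$ graphs. In particular, the cosmic Galois group
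$C_{0,0}$ is the Tannaka group of the category generated by the realizations of all varieties and pairs over $\Q$.
\end{Theorem}

\begin{proof}
Apply Theorem \ref{thmResidues} with $d=4$, where $\chi$ is trivial. Only finitely many residues are involved, and we let $n$
be the largest number of their vertices. Lemma \ref{lemParam} gives the first statement. By Lemma \ref{lemPrim} it applies to
primitive $\phi^4$ graphs, and faithfulness follows as in the proof of Theorem \ref{thmResidues}. For the last statement, take
for $\cM$ the category of realizations of \S\ref{motSec}. By definition, $C_{0,0}$ is the quotient of $G$ that acts faithfully
on a space of motivic periods containing the parametric periods. So it is equal to $G$.
\end{proof}

\begin{rem}
The Tate twists in Theorem \ref{thmCosmic} cannot be omitted. By \cite{Brown1}, the motivic Feynman periods of weight zero form
a finite dimensional space, while there are infinitely many simple Artin motives. The constraints in bounded weight found there
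thus do not restrict the Tannakian category that the Feynman periods generate.
\end{rem}

\begin{rem}\label{remOpen}
Two stronger statements are not proved here. The first is that the scalar periods $\int\Omega/\Psi_\Gamma^2$ of primitive graphs
alone give a faithful action; our proof uses numerators in an essential way. The second is that every real period, multiplied by
a power of $\pi$, is itself a convergent Euclidean Feynman integral. Faithfulness shows that the stabilizer of the Euclidean chains
contains no nontrivial normal subgroup, but it does not determine that stabilizer. Also, Theorems \ref{thmResidues} and
\ref{thmCosmic} are unconditional statements on motivic periods, and drawing conclusions on the transcendence of the numerical
values would require the period conjecture.
\end{rem}

\end{document}
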